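# A uniformly convex Banach space with the scalar-plus-compact property on all subspaces and quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a uniformly convex and uniformly smooth Banach space $X$ with a basis such that every operator from a subspace of $X$ to a quotient of $X$ is a scalar multiple of the canonical map plus a compact operator. This solves the reflexive and superreflexive scalar-plus-compact problems, and disproves Gowers's conjecture on operators from subspaces. It also gives an infinite-dimensional space $E$ for which the Banach space $\mathcal L(E)$ of all operators on $E$ is reflexive.

## 1. Introduction

Subspaces are closed, and operators are bounded and linear. A space has the *scalar-plus-compact property* if every operator on it is $\lambda I+K$ with $K$ compact. Lindenstrauss [18] asked whether an infinite-dimensional space can have this property.

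### Previous results

Gowers and Maurey [15] constructed a reflexive hereditarily indecomposable (HI) space. Every operator from one of its subspaces into the whole space is a multiple of the inclusion plus a *strictly singular* operator. Ferenczi [11] showed that all its infinite-dimensional quotients are HI, that is, the space is QHI. He also constructed a uniformly convex HI space [12]. In the Gowers–Maurey space, "strictly singular" cannot be replaced by "compact" [14, 3].

Argyros and Haydon [5] answered Lindenstrauss's question with an $\mathscr L_\infty$-space whose dual is $\ell_1$. That space and its later variants, such as those in [4], are not reflexive. The closest reflexive examples are due to Argyros and Motakis [6, 7]. In them, every operator is scalar plus strictly singular, and products of three, respectively two, strictly singular operators are compact.

To my knowledge, the following questions have remained open.

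1. Is there an infinite-dimensional reflexive, or even superreflexive, space with the scalar-plus-compact property?
2. Does every infinite-dimensional $X$ admit a subspace $Y$ and an operator $Y\to X$ that is not a multiple of the inclusion plus a compact operator? This was asked by Gowers [14] and Schlumprecht [26]. Gowers conjectured a positive answer for reflexive spaces. Sufficient conditions are given in [26, 1, 2].
3. Can $\mathcal L(E)$ be reflexive when $E$ is infinite-dimensional? This is impossible if $E$ has the approximation property [16, 8]. The Calkin algebra can be infinite-dimensional and reflexive [23].

### New results

**Theorem A.** *Let $0<\theta<1$. Over either the real or the complex field, there is an infinite-dimensional Banach space $X$ with a bimonotone basis and the following properties.*

1. *Both $X$ and $X^*$ are uniformly convex, with modulus of power type $2/(1-\theta)$.*
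2. *If $Y,Z$ are subspaces of $X$ and $\pi:X\to X/Z$ is the quotient map, then every operator $T:Y\to X/Z$ has the form*
$$T=\lambda\,\pi|_Y+K$$
*with $\lambda$ a scalar and $K$ compact. The same holds for $X^*$.*

**Corollary B.** *Every subspace of a quotient of $X$ or $X^*$ has the scalar-plus-compact property. In particular, $X$ and $X^*$ are QHI. In the complex case, every non-scalar operator on any of these spaces has a nontrivial hyperinvariant subspace.*

**Theorem C.** *There is a separable, infinite-dimensional, uniformly convex space $E$ such that $\mathcal L(E)$ is reflexive.*

Thus questions 1 and 3 have positive answers, and question 2 has a negative answer. The space in Theorem C fails the approximation property. (The abstract of [8] can be read as excluding such a space outright, but it presents that assertion as a consequence of a theorem that assumes the approximation property.)

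The proof of Theorem A uses only standard functional analysis and basic facts about $H^\infty$. Theorem C also uses a theorem of Szankowski, stated in Section 6.

### The method and its sources

In the Gowers–Maurey construction, the coding applies only to specially built vectors, on which a noncompact operator may be small. We use a coding that applies to averages of an *arbitrary* block sequence and an *arbitrary* block sequence of functionals, losing only an absolute constant.

To do this, we attach to each vector and each functional a nonnegative element of $\ell_2$, its *label*. We code by almost orthogonal subsets of $\ell_2$, called *colours*.

The colours are a variant of the sets used by Odell and Schlumprecht [24] to distort Hilbert space; see also Maurey [21]. Section 2 adapts their entropy argument and the estimates of [25, 15]. Coding goes back to Maurey and Rosenthal [22]. Uniform convexity comes from interpolating a family of norms [9], as in Ferenczi [12]. The new ingredients are the labelled norms, the addition lemma (Lemma 6), and their use with the colours.

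### Notation

Scalars are complex until the real case is treated in Section 6. We write $c_{00}^+$ for the nonnegative elements of $c_{00}$, and
$$f(x)=\langle f,x\rangle=\sum_jf(j)x(j).$$
Products, roots, maxima and inequalities of sequences are coordinatewise. For an interval $I\subset\mathbb N$, the restriction of $x$ to $I$ is $Ix$, and $\mathbb C^I$ is the set of vectors supported in $I$. Sets, or vectors, are *successive* if each set, or support, lies entirely before the next. A *positive unit vector* is a $v\in c_{00}^+$ with $\|v\|_2=1$. A vector is *rational* if its coordinates lie in $\mathbb Q+i\mathbb Q$. Null sets are ignored.

## 2. Colours in Hilbert space

Put $m_0=1$ and $n_0=2$. For $t\ge1$, put $m_t=4t\,16^t m_{t-1}$. Choose $\gamma_t\in(0,1)$ and then an integer $n_t>n_{t-1}$ such that
$$n_{t-1}^{1-\gamma_t}\le2,\qquad n_t^{1-\gamma_t}\ge2n_{t-1}m_t,\qquad n_t\ge m_t^{\,t}.$$
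In particular $n_t\ge16^t$.

Let $\mathcal N$ be the smallest subset of $c_{00}^+$ that contains $0$ and all $e_j$, and contains $m_t^{-1}(q_1+\dots+q_d)$ whenever $t\ge1$, $d\le n_t$ and $q_1,\dots,q_d\in\mathcal N$ are successive. It is closed under restrictions. Define
$$\|p\|_S=\sup_{q\in\mathcal N}\langle |p|,q\rangle,\qquad \|p\|_{(L)}=\sup\sum_{i=1}^L\|E_ip\|_S,$$
where the second supremum is over successive intervals. The norm $\|\cdot\|_S$ and its dual norm $\|\cdot\|_{S^*}$ are lattice norms lying between the $\ell_\infty$ and $\ell_1$ norms.

A *$t$-sum* is a sum of at most $n_t$ successive nonnegative vectors of $S^*$-norm at most $1$. Every $t$-sum $Q$ satisfies
$$\|Q\|_\infty\le1,\qquad \langle p,Q\rangle\le\|p\|_{(n_t)}\le m_t\|p\|_S\quad(p\ge0).\tag{1}$$

A *system of order $t$* consists of integers $t=b_0<b_1<\dots<b_{n_t}$ and vectors $p_i,q_i\ge0$ supported in $(b_{i-1},b_i]$, with
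$$\|p_i\|_{(n_{b_{i-1}})}\le1,\qquad\|q_i\|_{S^*}\le1.$$
Its *model* is
$$a=n_t^{-1/2}\sum_{i=1}^{n_t}\sqrt{p_iq_i}.$$
Each of its $n_t$ pieces has $\ell_2$-norm at most $n_t^{-1/2}\le4^{-t}$, so $\|a\|_2\le1$.

Call an index $i$ *$s$-exceptional* if $b_{i-1}<s<b_i$. There is at most one such index. If $Q$ is an $s$-sum and $A$ contains no $s$-exceptional index, then
$$\Big\langle\sum_{i\in A}p_i,Q\Big\rangle\le |A|+s.\tag{2}$$
Indeed, each index with $b_{i-1}\ge s$ contributes at most $1$ by (1). The indices with $b_i\le s$ together contribute at most $s$.

**Lemma 1.**

(a) *In a system of order $t$, $\|\sum_i p_i\|_S\le2n_t/m_t$.*

(b) *Let $a,a'$ be models of orders $s<t$. Let $a^\circ$ be $a$ with its $t$-exceptional piece, if any, deleted. Then $\langle a^\circ,a'\rangle\le4^{-t}$. Consequently $\langle a,a'\rangle\le2\cdot4^{-s}$.*

*Proof.* (a) Write $\gamma=\gamma_t$. We show by induction on the construction of $q\in\mathcal N$ that, for every set $A$ of $d\ge1$ indices,
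$$\Big\langle\sum_{i\in A}p_i,q\Big\rangle\le\frac d{m_t}+2n_{t-1}d^\gamma.$$
This is clear for $q=0$ and $q=e_j$. Let $q=m_s^{-1}\sum_j q'_j$, with at most $n_s$ successive $q'_j\in\mathcal N$.

If $s\ge t$, then (2) and $\|p_i\|_S\le1$ give the bound $(d+s)/m_s+1\le d/m_t+2$.

If $s<t$, at most $n_s$ of the $p_i$ meet the supports of two or more of the $q'_j$, and each of these contributes at most $1$. Group the others according to the $q'_j$ they meet. The induction hypothesis and concavity give the bound
$$n_{t-1}+\frac1{m_s}\Big(\frac d{m_t}+2n_{t-1}n_s^{1-\gamma}d^\gamma\Big)\le\frac d{m_t}+2n_{t-1}d^\gamma,$$
since $m_s\ge4$ and $n_s^{1-\gamma}\le2$. Now take $d=n_t$.

(b) Let $P^\circ$ be the sum of the non-exceptional $p_i$ of the first system, and $Q$ the sum of its $q_i$. Let $P',Q'$ be the full sums for the second system. By Cauchy–Schwarz, (1), (2) and (a),
$$\langle a^\circ,a'\rangle^2\le\frac{\langle P^\circ,Q'\rangle\langle P',Q\rangle}{n_sn_t}\le\frac{2(n_s+t)m_s}{n_sm_t}\le\frac{4t\,m_{t-1}}{m_t}=16^{-t}.\qquad\square$$

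**Definition.** A vector $v\in c_{00}^+$ *has colour $t$* if it is supported in $(t,\infty)$, satisfies $\|v\|_2>1/2$, and satisfies $\|v-a\|_2<4^{-t}$ for some model $a$ of order $t$.

Such a vector has $\|v\|_2<2$. Having colour $t$ is an open condition among nonnegative vectors supported in a fixed finite subset of $(t,\infty)$.

**Lemma 2.**

(a) *If $v,v'$ have colours $s<t$, then $\langle v,v'\rangle\le5\cdot4^{-s}$.*

(b) *Let $v_1,\dots,v_d$ have distinct colours $t_1,\dots,t_d$. If $w\in c_{00}^+$ is supported in $(R,\infty)$ for an integer $R\ge d$, then*
$$\sum_j\langle w,v_j\rangle^2\le9\|w\|_2^2.$$

*Proof.* (a) Replacing $v,v'$ by their models changes the inner product by at most $2\cdot4^{-s}+4^{-t}$. Apply Lemma 1(b).

(b) Assume $\|w\|_2=1$. Replace each $v_j$ by its model. When $t_j\le R$, also delete all pieces with $b_{i-1}<R$; at most one of these meets the support of $w$. Call the resulting vectors $a_j$. Then $|\langle w,v_j-a_j\rangle|\le2\cdot4^{-t_j}$, and the sequence of these errors has $\ell_2$-norm less than $1$.

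If $t_i<t_j\le R$, the $t_j$-exceptional piece of $a_i$ has been deleted, so $\langle a_i,a_j\rangle\le4^{-t_j}$. The Gram matrix of the $a_j$ with $t_j\le R$ therefore has row sums at most
$$\sup_t\Big(1+(t-1)4^{-t}+\sum_{s>t}4^{-s}\Big)\le2.$$
The Gram matrix of the remaining $a_j$ has row sums at most $1+2R\,4^{-R}\le2$. Both matrices have operator norm at most $2$. Hence $\sum_j\langle w,a_j\rangle^2\le4$, and (b) follows. $\square$

We next show that every colour can be reached by averaging. A positive unit vector $v$ is *$b$-regular* if there are $p,q\ge0$, supported in the support of $v$, such that
$$\|p\|_{(n_b)}\le1,\qquad\|q\|_{S^*}\le1,\qquad\|v-\sqrt{pq}\|_2<4^{-b}.$$
A $b$-regular vector is $b'$-regular for all $b'\le b$. The definitions give the following fact.

**(C)** *If $t=b_0<\dots<b_{n_t}$, and $v_i$ is $b_{i-1}$-regular and supported in $(b_{i-1},b_i]$, then $n_t^{-1/2}\sum_iv_i$ has colour $t$.*

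For successive positive unit vectors $v_i$ and a finite nonempty set $A$, write $v_A=|A|^{-1/2}\sum_{i\in A}v_i$.

**Lemma 3.** *For every $b$ and $\varepsilon>0$ there is $N$ with the following property. Let $J_1,\dots,J_N$ be successive finite intervals. Let $v_i,w_i$ be countably valued measurable functions on a probability space, whose values are positive unit vectors supported in $J_i$. Then there is a nonempty $A\subset\{1,\dots,N\}$ such that $v_A$ and $w_A$ are both $b$-regular outside a set of measure at most $\varepsilon$.*

*Proof.* For a finitely supported probability vector $h$, put
$$\Phi(h)=\min\Big\{-\sum_{j\in\operatorname{supp}h}h(j)\log q(j):\ q\ge0,\ \|q\|_{S^*}\le1\Big\}.$$
We have $0\le\Phi(h)\le\log|\operatorname{supp}h|$. There is a minimizer $q$ with the same support as $h$. Differentiating along the segment from $q$ to any other admissible $q'$ gives $\langle h/q,q'\rangle\le1$. Thus $\|h/q\|_S\le1$.

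Suppose $h=D^{-1}\sum_{i=1}^Dh_i$, where the $h_i$ are successive probability vectors with minimizers $q_i$. Put
$$\Delta=\Phi(h)-D^{-1}\sum_i\Phi(h_i).$$
Restricting a minimizer $q$ for $h$ shows that $\Delta\ge0$. Testing with $m_t^{-1}\sum_i q_i$ shows that
$$\Delta\le\log m_t\quad\text{if }D\le n_t.\tag{3}$$

Let $L=n_b$ and $p=(D+L)^{-1}\sum_ih_i/q_i$. For successive intervals $E_1,\dots,E_L$, there are at most $D+L$ pairs $(i,j)$ such that $E_j$ meets the support of $h_i$. Hence $\|p\|_{(L)}\le1$. By Jensen's inequality,
$$\langle\sqrt h,\sqrt{pq}\rangle\ge\exp\Big(\frac12\sum_jh(j)\log\frac{p(j)q(j)}{h(j)}\Big)=\exp\Big(-\frac{\Delta+\log(1+L/D)}2\Big).$$
Since $\langle p,q\rangle\le1$, it follows that
$$\|\sqrt h-\sqrt{pq}\|_2^2\le\Delta+L/D.\tag{4}$$

Fix $D\ge2$ with $L/D<16^{-b}/2$. For a large $t$, put $\ell=\lfloor\log n_t/\log D\rfloor$ and $N=D^\ell$. For $0\le j\le\ell$, divide $\{1,\dots,N\}$ into consecutive groups of size $D^j$. Let $\phi_j$ be the average, over these groups $A$, of $\int(\Phi(v_A^2)+\Phi(w_A^2))$.

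By (3), applied to $N$ vectors, $\phi_\ell-\phi_0\le2\log m_t$. So there is a group $A$ for which the two increments $\Delta$, computed from its $D$ immediate subgroups, have sum of integral at most $2\log m_t/\ell$. This bound tends to zero as $t\to\infty$, because $n_t\ge m_t^t$. For $t$ large in terms of $b$ and $\varepsilon$, Markov's inequality shows that both increments are less than $16^{-b}/2$ outside a set of measure at most $\varepsilon$. Apply (4). $\square$

## 3. Labelled norms

Fix $\theta\in(0,1)$ and an integer $k$ with
$$k^{\theta/2}\ge2\cdot10^6.\tag{5}$$
Let $\omega$ be normalized Lebesgue measure on the unit circle $\mathbb T$. Fix a half-open arc $\Gamma$ with $\omega(\Gamma)=\theta$, and let $\mu$ be normalized Lebesgue measure on $\Gamma$. Give $\Gamma$ the topology generated by its half-open dyadic subarcs. This topology is second countable and has the usual Borel sets.

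A *pair* is an element $(f,v)$ of $c_{00}\times c_{00}^+$. A *step pair* is a function from $\Gamma$ to the rational pairs that is constant on each dyadic subarc of some generation. A *history* is a sequence of at most $k$ step pairs, possibly empty. We write $\eta|l$ for the initial segment of $\eta$ of length $l$.

There are countably many histories. Choose an injection $\sigma$ from the histories to $\mathbb N$ such that $\sigma(\eta)$ exceeds

- $\sigma(\eta')$ for every proper initial segment $\eta'$ of $\eta$, and
- every integer in the support of either component of any value of a term of $\eta$.

For $z\in\Gamma$, let $W_z$ be the smallest set of pairs with the following properties.

**(W1)** It contains $(e_j,e_j)$ for all $j$.

**(W2)** It is convex. If it contains $(f,v)$, it contains every pair $(cIf,v')$ with $c\in\mathbb C$, $I$ an interval and $v'\ge|c|^2Iv$.

**(W3)** Let $\eta=(\xi_1,\dots,\xi_k)$ be a history. Suppose that, for every $l$, the pair $\xi_l(z)=(f_l,v_l)$ belongs to $W_z$ and $v_l$ has colour $\sigma(\eta|(l-1))$. Then
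$$\Big(\sum_{l=1}^kf_l,\ 36\sum_{l=1}^kv_l\Big)\in W_z.$$

In (W3), $v_l$ is supported in
$$E_l=\big(\sigma(\eta|(l-1)),\ \sigma(\eta|l)\big].\tag{6}$$
These intervals are consecutive and disjoint. Induction on the rules therefore gives $|f|^2\le v$ for all $(f,v)\in W_z$. Also, by (W2),
$$(f_i,v_i)\in W_z\ \ (1\le i\le N)\quad\Longrightarrow\quad\Big(\sum_i f_i,\ N\sum_i v_i\Big)\in W_z.\tag{7}$$

Define
$$\|x\|_z=\sup\{|f(x)|:(f,v)\in W_z,\ \|v\|_2\le1\},$$
and let $\|\cdot\|_z^*$ be the dual norm on $c_{00}$. Both norms lie between the $\ell_\infty$ and $\ell_1$ norms, and interval projections are contractive for both. If $(f,v)\in W_z$, then $\|f\|_z^*\le\|v\|_2^{1/2}$.

Call $w\in c_{00}^+$ a *$z$-label of $x$* if
$$|f(x)|^2\le\langle w,v\rangle\qquad\text{for all }(f,v)\in W_z.$$
In that case $\|x\|_z^2\le\|w\|_2$, and $|c|^2w$ is a $z$-label of $cx$. A label remains a label if it is increased, or restricted to an interval containing the support of $x$.

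**Lemma 4.** *Let $J$ be a finite interval.*

(a) *For each pair $(f,v)$, the set $\{z:(f,v)\in W_z\}$ is open.*

(b) *Suppose $(f,v)\in W_z$ is supported in $J$, and $v'\in c_{00}^+$ satisfies $v'>v$ at every point of $J$. Then $(f',v')\in W_{z'}$ for all $(z',f')$ in a neighbourhood of $(z,f)$ in $\Gamma\times\mathbb C^J$.*

(c) *If $f\in\mathbb C^J$ and $\|f\|_z^*<1$, then $(f,v)\in W_z$ for some $v$ supported in $J$ with $\|v\|_2<1$.*

(d) *Every $x\in\mathbb C^J$ has a $z$-label $w$ supported in $J$ with $\|w\|_2\le\|x\|_z^2$.*

*Proof.* (a) A derivation of $(f,v)\in W_z$ uses finitely many step pairs. They are all constant on some dyadic arc containing $z$, and the same derivation is valid throughout that arc.

(b) If $g\in\mathbb C^J$ and $\|g\|_1\le\delta$, then (W1) and (W2) give $(g,\delta^21_J)\in W_{z'}$ for every $z'$. For $z'$ near $z$ and $0<s<1$, part (a), scaling and convexity give
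$$\Big(f+g,\ \frac v{1-s}+\frac{\delta^2}s1_J\Big)\in W_{z'}.$$
Choose $s$ and then $\delta$ so small that the second component is at most $v'$.

(c) Consider the set of $f\in\mathbb C^J$ for which $(f,v)\in W_z$ for some $v$ supported in $J$ with $\|v\|_2\le1$. It is absolutely convex and norms $(\mathbb C^J,\|\cdot\|_z)$. Its closure is therefore the dual unit ball. By finite dimensionality, it contains the open dual ball. Apply this to $cf$ with $c>1$ close to $1$, and rescale.

(d) We may assume $\|x\|_z=1$. The set
$$\{v:\ \operatorname{supp}v\subset J,\ (f,v)\in W_z\text{ for some }f\text{ with }f(x)=1\}$$
is nonempty and convex, and its elements have $\ell_2$-norm at least $1$. Let $v_0$ be the point of its closure nearest to $0$, and put $w=v_0/\|v_0\|_2^2$. Then $w\ge0$, $\|w\|_2\le1$, and $\langle w,v\rangle\ge1$ on this set. If $(f,v)\in W_z$ and $f(x)\ne0$, the set contains $Jv/|f(x)|^2$. So $w$ is a $z$-label of $x$. $\square$

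By (a), $\|x\|_z$ is a Borel function of $(z,x)$. Taking a supremum over rational $x$ shows that the dual norm is also Borel.

**Lemma 5.** *Let $J$ be a finite interval, and let $F,G:\Gamma\to\mathbb C^J$ be Borel, with $\|F(z)\|_z<1$ and $\|G(z)\|_z^*<1$. There are countably valued Borel functions $w,v$, whose values are positive unit vectors supported in $J$, such that $w(z)$ is a $z$-label of $F(z)$ and $(G(z),v(z))\in W_z$.*

*Proof.* Enumerate the nonzero rational nonnegative vectors supported in $J$ with $\ell_2$-norm less than $1$.

By Lemma 4(d), one of them is a $z$-label of $F(z)$. Choose the first. This choice is Borel, because $\{(z,x):w\text{ is a }z\text{-label of }x\}$ is closed by Lemma 4(a).

By Lemma 4(b),(c), there is a first $v$ for which $(z,G(z))$ lies in the interior of $\{(z',f)\in\Gamma\times\mathbb C^J:(f,v)\in W_{z'}\}$. This choice is also Borel. Finally normalize both vectors, which only increases them. $\square$

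### Adding labelled vectors

For a history $\eta$ and $w\in c_{00}^+$, put
$$\tau_\eta(w)=\sup\{\langle w,v\rangle:\ v\text{ has colour }\sigma(\eta')\text{ for some history }\eta'\text{ extending }\eta\},$$
where $\eta'=\eta$ is allowed. The function $\tau_\eta$ is sublinear and continuous, and $\tau_\eta(w)\le2\|w\|_2$.

Distinct histories of the same length have no common extension. Thus, if $H$ is a finite set of histories of the same length and $w$ is supported in $(|H|,\infty)$, Lemma 2(b) gives
$$\sum_{\eta\in H}\tau_\eta(w)^2\le9\|w\|_2^2.\tag{8}$$

In the next lemma, it is essential that $k$ occurs only in the correction term $r$.

**Lemma 6 (addition lemma).** *Fix $z\in\Gamma$. Let $J_1,\dots,J_N$ be successive finite intervals, let $x_i\in\mathbb C^{J_i}$ have a $z$-label $w_i$ supported in $J_i$, and put $u=\sum_i x_i$. For a nonempty history $\eta$, let $(f_\eta,v_\eta)$ be the value at $z$ of its last term. Define*
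$$\rho_\eta=\min\Big\{|f_\eta(u)|,\ \sum_{i\ge2:\ \max J_{i-1}\ge\sigma(\eta)}\tau_\eta(w_i)^{1/2}\Big\},\tag{9}$$
$$r=2k^2\max_{\eta:\,v_\eta\ne0}\ \rho_\eta^2\,\frac{v_\eta}{\|v_\eta\|_2}.$$
*Then $w=36\sum_iw_i+r$ is a $z$-label of $u$, and*
$$\|r\|_2^2\le4k^4\sum_\eta\rho_\eta^4.\tag{10}$$

*Proof.* Only finitely many $\rho_\eta$ are nonzero, because $\sigma$ is injective. So $r\in c_{00}^+$, and (10) is immediate.

We prove by induction on the rules that every $(f,v)\in W_z$ satisfies
$$|(If)(u)|^2\le\langle w,Iv\rangle\quad\text{for every interval }I.$$
This holds for (W1), since $|x_i|^2\le w_i$. It is preserved by (W2).

Consider an application of (W3), with history $\eta$ and pairs $(f_l,v_l)$ satisfying the induction hypothesis. Fix $I$ and put
$$A=\Big\langle w,\ I\sum_lv_l\Big\rangle^{1/2}.$$
We must show that $|\sum_l(If_l)(u)|\le6A$. By induction, each single term has modulus at most $A$.

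Call $l$ *inner* if the interval $E_l$ in (6) is contained in $I$. At most two indices that are not inner contribute, and together they contribute at most $2A$. For inner $l$, the definition of $r$ and the inequality $\|v_l\|_2>1/2$ give
$$k\rho_{\eta|l}\le\langle r,v_l\rangle^{1/2}\le A.\tag{11}$$
If $|f_l(u)|=\rho_{\eta|l}$ for every inner $l$, the inner terms contribute at most $A$, and we are done.

Otherwise, let $l_0$ be the first inner index at which equality fails, and put $\zeta=\eta|l_0$. Then $\rho_\zeta$ equals the sum in (9). The inner terms before $l_0$ contribute at most $A$ by (11), and the term $l_0$ contributes at most $A$. It remains to show that $|g(u)|\le2A$, where $g$ is the sum of the inner $f_l$ with $l>l_0$.

The functional $g$ is supported in $(\sigma(\zeta),\infty)$, and it is the restriction of $\sum_lf_l$ to a subinterval of $I$. Hence $(g,36I\sum_l v_l)\in W_z$. Since $w_i$ is a $z$-label of $x_i$,
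$$|g(x_i)|^2\le36\Big\langle w_i,\ I\sum_lv_l\Big\rangle\le A^2\quad\text{for every }i.$$
The indices $i$ that do not occur in the sum defining $\rho_\zeta$ form an initial segment of $\{1,\dots,N\}$. All but the last of them have $\max J_i<\sigma(\zeta)$, and hence $g(x_i)=0$. So these indices contribute at most $A$ to $g(u)$.

For $l>l_0$, the colour of $v_l$ is the code of an extension of $\zeta$. Thus $|g(x_i)|\le k\,\tau_\zeta(w_i)^{1/2}$. The remaining indices $i$ therefore contribute at most $k\rho_\zeta$, which is at most $A$ by (11). $\square$

For a function $r:\Gamma\to\ell_2$, write $\|r\|_{L_2}=(\int\|r(z)\|_2^2\,d\mu)^{1/2}$.

**Lemma 7.** *Let $(J_n)$ be successive finite intervals. Let $w_n:\Gamma\to c_{00}^+$ be Borel and supported in $J_n$, with $\sup_n\|w_n\|_{L_2}<\infty$. Given $N$ and $\varepsilon>0$, there is an infinite $M\subset\mathbb N$ with the following property.*

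*Suppose $A\subset M$, $1\le|A|\le N$, and $F_n:\Gamma\to\mathbb C^{J_n}$ are Borel functions such that $w_n(z)$ is a $z$-label of $F_n(z)$. Then there is a Borel $r\ge0$ with $\|r\|_{L_2}\le\varepsilon$ such that*
$$36\sum_{n\in A}w_n(z)+r(z)\quad\text{is a $z$-label of}\quad\sum_{n\in A}F_n(z).$$

*Proof.* Pass to a subsequence along which
$$c_\eta(n)=\int\tau_\eta(w_n(z))^2\,d\mu(z)$$
converges, say to $c_\eta$, for every history $\eta$. By (8), the sum of the $c_\eta$ over histories of any one length is at most $9\sup_n\|w_n\|_{L_2}^2$. Hence $\sum_\eta c_\eta<\infty$.

Let $\delta>0$, and choose $R$ with $\sum_{\sigma(\eta)>R}c_\eta<\delta$. Choose $M=\{j_1<j_2<\cdots\}$ inductively so that $\min J_{j_1}>R$ and
$$\sum_{R<\sigma(\eta)\le\max J_{j_{i-1}}}c_\eta(j_i)<\delta\qquad(i\ge2).$$
This is possible because each sum has finitely many terms.

Apply Lemma 6, at each $z$, to $(F_n(z))_{n\in A}$. The resulting $r$ is Borel. If $\sigma(\eta)\le R$, then $f_\eta$ is supported before all these vectors, so $\rho_\eta=0$. For the other histories, Hölder's inequality bounds $\rho_\eta^4$ by $N^3\sum\tau_\eta(w_n)^2$, summed over the indices occurring in (9). Therefore
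$$\|r\|_{L_2}^2\le4k^4N^4\delta.$$
Take $\delta$ small. $\square$

## 4. The space

For $z\in\mathbb T\setminus\Gamma$, put $\|\cdot\|_z=\|\cdot\|_z^*=\|\cdot\|_2$. Let $\mu'$ be normalized Lebesgue measure on $\mathbb T\setminus\Gamma$. For a finite interval $J$, let $H^\infty(J)$ be the space of bounded analytic functions from the unit disc to $\mathbb C^J$, identified with their boundary values. Define
$$\|x\|=\inf\Big\{\operatorname*{ess\,sup}_{z\in\mathbb T}\|F(z)\|_z:\ F\in H^\infty(J)\text{ for some }J,\ F(0)=x\Big\}.$$
One may use any fixed $J$ containing the support of $x$. We have $\|x\|_\infty\le\|x\|\le\|x\|_1$, and interval projections are contractive.

Let $X$ be the completion of $c_{00}$ in this norm. Then $(e_j)$ is a normalized bimonotone basis of $X$. We denote the norm of $X^*$ by $\|\cdot\|^*$. The following facts are standard in interpolation theory [9], and we include their proofs.

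**Lemma 8.**

(a) *For $F\in H^\infty(J)$,*
$$\|F(0)\|\le\Big(\int\|F(z)\|_z\,d\mu\Big)^\theta\Big(\int\|F(z)\|_2\,d\mu'\Big)^{1-\theta}.$$
*The same inequality holds for the dual norms.*

(b) *For $f\in\mathbb C^J$ there is $G\in H^\infty(J)$ with $G(0)=f$ and $\|G(z)\|_z^*\le\|f\|^*$ on $\mathbb T$.*

(c) *Put $\nu=2/(1-\theta)$. In both $X$ and $X^*$, any $x,y$ in the unit ball satisfy*
$$\Big\|\frac{x+y}2\Big\|^\nu+\Big\|\frac{x-y}2\Big\|^\nu\le1.$$

*Proof.* (a) Divide $F$ by an outer function with boundary modulus $\|F(z)\|_z+\delta$, and let $\delta\downarrow0$. This gives
$$\|F(0)\|\le\exp\int\log\|F(z)\|_z\,d\omega.\tag{12}$$
Subharmonicity of $\log|\langle G,F\rangle|$ and the definition of $\|\cdot\|$ give the corresponding inequality for $\|G(0)\|^*$. Apply Jensen's inequality on $\Gamma$ and on its complement.

(b) By (12), $|f(F(0))|\le\|f\|^*\int\|F(z)\|_z\,d\omega$ for $F\in H^\infty(J)$. Extend this functional, with the same bound, to all integrable $\mathbb C^J$-valued functions. The extension is represented by a bounded function $G$. Testing on functions $1_Ex$, with $E$ measurable and $x$ rational, gives $\|G(z)\|_z^*\le\|f\|^*$. Moreover $\int G\,d\omega=f$ and $\int z^nG\,d\omega=0$ for $n\ge1$. Hence $G\in H^\infty(J)$ and $G(0)=f$.

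(c) Let $x,y\in c_{00}$ have norm less than $1$. Choose analytic extensions $F_1,F_2$ with boundary norms at most $1$. By (a),
$$\Big\|\frac{x\pm y}2\Big\|^\nu\le\int\Big\|\frac{F_1\pm F_2}2\Big\|_2^2\,d\mu'.$$
Add the two inequalities and use the parallelogram law. By density, the assertion holds in $X$. So $X$ is uniformly convex and hence reflexive. Its basis is therefore shrinking, and $c_{00}$ is dense in $X^*$. The same argument, using (b), now applies to $X^*$. $\square$

This proves part 1 of Theorem A. Put
$$\kappa=\frac\theta4+\frac{1-\theta}2=\frac12-\frac\theta4.$$

## 5. The main estimate

**Proposition 9.** *Let $(J_n)$ be successive finite intervals. Let $x_n,f_n\in\mathbb C^{J_n}$ satisfy*
$$\|x_n\|\le1,\qquad0<\|f_n\|^*\le1,\qquad f_n(x_n)=0.$$
*Then there are finitely supported sequences $(\alpha_n),(\beta_n)$ in $[0,1]$ such that*
$$\sum_n\alpha_n\beta_n=k,\qquad\Big\|\sum_n\alpha_nx_n\Big\|\le10^3k^\kappa,\qquad\Big\|\sum_n\beta_nf_n\Big\|^*\le10^3k^\kappa.$$

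*Proof.* A *packet* on a finite interval $J$, with constant $C\ge1$ and error $\varepsilon$, consists of

- functions $F,G\in H^\infty(J)$;
- countably valued Borel functions $w,v$ on $\Gamma$, whose values are positive unit vectors supported in $J$;
- a Borel function $r:\Gamma\to c_{00}^+$, supported in $J$, with $\|r\|_{L_2}\le\varepsilon$.

We require four properties.

**(P1)** $\langle G,F\rangle\equiv0$.

**(P2)** On $\mathbb T\setminus\Gamma$, $\|F(z)\|_2\le1$ and $\|G(z)\|_2\le1$.

**(P3)** On $\Gamma$, $(G(z),v(z))\in W_z$, and $C(w(z)+r(z))$ is a $z$-label of $F(z)$.

**(P4)** $4F(0)=\sum\alpha_nx_n$ and $4G(0)=\sum\beta_nf_n$, where the sums are over the $n$ with $J_n\subset J$, the coefficients lie in $[0,1]$, and $\sum\alpha_n\beta_n=1$.

**Step 1: initial packets.** Fix $n$. Choose $h\in\mathbb C^{J_n}$ with $\|h\|=1$ and $f_n(h)=\|f_n\|^*$. Choose $F^0,H,G^0\in H^\infty(J_n)$ with
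$$F^0(0)=x_n,\qquad H(0)=h,\qquad G^0(0)=f_n/\|f_n\|^*,$$
such that $\|F^0(z)\|_z$, $\|H(z)\|_z$ and $\|G^0(z)\|_z^*$ are at most $5/4$ on $\mathbb T$. Put
$$F=\tfrac14\big(\langle G^0,H\rangle F^0-\langle G^0,F^0\rangle H\big),\qquad G=\tfrac14\|f_n\|^*G^0.$$
Then $\langle G,F\rangle\equiv0$, $4F(0)=x_n$ and $4G(0)=f_n$. The boundary norms of $F$ and $G$ are less than $1$, since $2(5/4)^3<4$. Lemma 5 gives a packet on $J_n$ with constant $1$ and error $0$.

**Step 2: averaging packets.** For $N\ge1$, let $\varphi_N$ be the outer function with $\varphi_N(0)>0$ whose modulus is $N^{-1/4}$ on $\Gamma$ and $N^{-1/2}$ elsewhere on $\mathbb T$. Put $\psi_N=1/(N\varphi_N)$. Its modulus is $N^{-3/4}$ on $\Gamma$ and $N^{-1/2}$ elsewhere on $\mathbb T$.

Given packets on successive intervals and a finite nonempty set $A$ of their indices, form
$$F_A=\varphi_{|A|}\sum_{j\in A}F_j,\qquad G_A=\psi_{|A|}\sum_{j\in A}G_j,$$
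together with $w_A$ and $v_A$ as in Section 2. We regard these as supported on the smallest interval containing the intervals of the packets in $A$.

Properties (P1) and (P2) hold because the supports are disjoint. Property (P4) holds because $\varphi_N(0),\psi_N(0)\in(0,1]$ and $\varphi_N\psi_N=1/N$. By (7) and scaling, $(G_A(z),v_A(z))\in W_z$.

Suppose we have an infinite sequence of such packets, with constant $C$ and errors tending to zero. Apply Lemma 7 to the labels $C(w_j+r_j)$. For $A$ as in that lemma, $F_A(z)$ has the $z$-label
$$36C\Big(w_A+|A|^{-1/2}\sum_{j\in A}r_j\Big)+|A|^{-1/2}r,$$
where $\|r\|_{L_2}$ is as small as we wish. By disjointness, the $L_2$-norm of $|A|^{-1/2}\sum_{j\in A}r_j$ is at most the largest error in $A$. Restricting the label to the relevant interval, and discarding finitely many indices, we obtain:

**(A)** *For every $N$ and $\varepsilon>0$ there is an infinite $M$ such that the average over any $A\subset M$ with $1\le|A|\le N$ is a packet with constant $36C$ and error $\varepsilon$.*

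**Step 3: packets of a prescribed colour.** For each $j$, take the $N$ given by Lemma 3 with $b=j$ and $\varepsilon=1/j$. Apply (A) to the initial packets with this $N$ and error $1/j$. Then apply Lemma 3 to $N$ packets with indices far out in $M$.

Doing this for $j=1,2,\dots$ gives a sequence of packets on successive intervals. The $j$th has constant $36$ and error $1/j$. Its functions $w,v$ are both $j$-regular outside a set of measure at most $1/j$.

Now fix $t,R\in\mathbb N$ and $\varepsilon\in(0,1)$. Apply (A) to this new sequence, with $N=n_t$ and error $\varepsilon^2/2$. Choose $j_1<\dots<j_{n_t}$ in the resulting set $M$ so that

- $j_1\ge t$ and $n_t/j_1\le\varepsilon/2$;
- the interval of packet $j_1$ lies after $\max(t,R)$;
- $j_{i+1}$ is at least the right endpoint of the interval of packet $j_i$.

Average these packets. Fact (C) and Chebyshev's inequality give:

**(B)** *There is a packet on an interval lying after $\max(t,R)$, with constant $36^2$ and error at most $1$, such that, outside a set of measure at most $\varepsilon$, both $w(z)$ and $v(z)$ have colour $t$ and $\|r(z)\|_2\le\varepsilon$.*

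**Step 4: coding.** Fix a small $\varepsilon>0$ and a large integer $R$, both to be chosen in terms of $k$. We construct a history $\eta^*=(\xi_1,\dots,\xi_k)$ and $k$ packets.

Given $\xi_1,\dots,\xi_{l-1}$, put $t_l=\sigma(\xi_1,\dots,\xi_{l-1})$. Apply (B) with parameters $t_l$, $R$ and $\varepsilon/t_l$. Denote the resulting packet by $(F_l,G_l,w_l,v_l,r_l)$ and its interval by $I_l$.

For every $z$ outside the exceptional set in (B), there is a rational pair $(g,\tilde v)$ supported in $I_l$ such that
$$\begin{gathered}(g,\tilde v)\in W_z,\qquad \tilde v\text{ has colour }t_l,\qquad\operatorname{supp}\tilde v=I_l,\\ \|g-G_l(z)\|_1<\varepsilon,\qquad|g(F_l(z))|<\varepsilon.\end{gathered}\tag{13}$$
Indeed, choose $\tilde v$ slightly larger than $v_l(z)$ at every point of $I_l$. Then choose $g$ close to $G_l(z)$, using Lemma 4(b) and (P1).

For a fixed rational pair, (13) is a Borel condition on $z$. Choosing the first suitable pair gives a countably valued Borel function. Approximate finitely many of its level sets by finite unions of dyadic arcs. This gives a step pair $\xi_l=(g_l,\tilde v_l)$ such that (13) and the conclusions of (B) hold outside a set of measure at most $2\varepsilon$.

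Some value of $\tilde v_l$ has support $I_l$. Hence
$$\max I_l<t_{l+1}<\min I_{l+1}\qquad(l<k).\tag{14}$$
Let $\Omega\subset\Gamma$ be the set on which (13) and the conclusions of (B) hold for all $l$. Then $\mu(\Gamma\setminus\Omega)\le2k\varepsilon$. Put $F=\sum_lF_l$ and $G=\sum_lG_l$.

**Step 5: the estimate for $G$.** For $z\in\Omega$, rule (W3) applies to $\eta^*$. The $\tilde v_l(z)$ are disjointly supported and have norm less than $2$. Hence
$$\|G(z)\|_z^*\le(72\sqrt k)^{1/2}+k\varepsilon\qquad(z\in\Omega).$$
On all of $\Gamma$, (P3) gives $\|G(z)\|_z^*\le k$. For small $\varepsilon$, it follows that
$$\int\|G(z)\|_z^*\,d\mu\le9k^{1/4}.\tag{15}$$

**Step 6: the estimate for $F$.** Fix $z\in\Omega$. Apply Lemma 6 to the vectors $F_i(z)$, the intervals $I_i$ and the labels $36^2(w_i(z)+r_i(z))$. We consider three kinds of nonempty history $\eta$.

*(i) $\sigma(\eta)\le R$.* Then $f_\eta(F(z))=0$, so $\rho_\eta=0$.

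*(ii) $\eta=\eta^*|l$ for some $l$.* Then $\rho_\eta\le|\langle g_l(z),F_l(z)\rangle|<\varepsilon$.

*(iii) All other $\eta$.* Suppose that $i$ occurs in the sum (9). By (14), $R<\sigma(\eta)<t_i$. No extension of $\eta$ equals $\eta^*|(i-1)$. So the code of every extension of $\eta$ is different from $t_i$ and is at least $\sigma(\eta)$. Since $w_i(z)$ has colour $t_i$, Lemma 2(a) gives
$$\tau_\eta\big(w_i(z)+r_i(z)\big)\le5\cdot4^{-\sigma(\eta)}+2\varepsilon/t_i.$$
For a fixed $i$ there are fewer than $t_i$ such histories. The squares of these bounds therefore sum to at most $50\cdot16^{-R}+8\varepsilon^2$.

Combining the three cases with Hölder's inequality, we get
$$\sum_\eta\rho_\eta^4\le k\varepsilon^4+k^4\,36^4\big(50\cdot16^{-R}+8\varepsilon^2\big).$$
By (10), the correction term in Lemma 6 is uniformly small on $\Omega$ when $\varepsilon$ is small and $R$ is large. The main term of the label has norm at most $36^3(1+\varepsilon)\sqrt k$. Since $36^{3/2}=216$, we can arrange that
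$$\|F(z)\|_z\le217k^{1/4}\qquad(z\in\Omega).$$

By (P3), $\int\|F_l(z)\|_z^2\,d\mu\le2\cdot36^2$ for each $l$. By Cauchy–Schwarz, the integral of $\|F(z)\|_z$ over $\Gamma\setminus\Omega$ is therefore at most $72k\sqrt{k\varepsilon}$. For small $\varepsilon$ and large $R$, we conclude that
$$\int\|F(z)\|_z\,d\mu\le220k^{1/4}.\tag{16}$$

On $\mathbb T\setminus\Gamma$, both $F$ and $G$ have $\ell_2$-norm at most $\sqrt k$. Lemma 8(a), (15) and (16) give
$$\|4F(0)\|\le880k^\kappa,\qquad\|4G(0)\|^*\le36k^\kappa.$$
Adding the representations (P4) of the $k$ packets completes the proof. $\square$

## 6. Proofs of the main results

**Proposition 10.** *Let $Y\subset X$ and $V\subset X^*$ be subspaces, and let $B$ be a bounded bilinear form on $Y\times V$. There is a scalar $\lambda$ such that*
$$B(x_n,f_n)-\lambda f_n(x_n)\longrightarrow0$$
*for all weakly null sequences $(x_n)$ in $Y$ and $(f_n)$ in $V$.*

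*Proof.* Let $d$ be the supremum of $\limsup|B(x_n,f_n)|$ over all weakly null sequences in the unit balls of $Y$ and $V$ with $f_n(x_n)\to0$. Then $d\le\|B\|$. We first show that $d=0$.

Suppose $d>0$. Choose such sequences with $B(x_n,f_n)\to\delta$ and $|\delta|>d/2$. By weak nullity, we may pass to a subsequence with
$$\sum_{n\ne m}|B(x_n,f_m)|<\infty.$$
After passing to a further subsequence, there are $\tilde x_n,\tilde f_n$ satisfying the hypotheses of Proposition 9 with
$$\sum_n\big(\|x_n-\tilde x_n\|+\|f_n-\tilde f_n\|^*\big)<\infty.$$
To see this, first restrict $x_n$ and $f_n$ to common successive intervals by a gliding hump argument. The norms of the $f_n$ are eventually bounded below, since $\delta\ne0$. A perturbation of the restricted $x_n$ by $o(1)$, within the same interval, therefore makes the pairing exactly zero. Rescale by $1-o(1)$, and pass to a subsequence to make the errors summable.

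For each $j$, apply Proposition 9 to the tail $n\ge j$. With the resulting coefficients, put
$$u_j=\sum_n\alpha_n^{(j)}x_n\in Y,\qquad g_j=\sum_n\beta_n^{(j)}f_n\in V.$$
All coefficients lie in $[0,1]$. So these vectors differ by $o(1)$ from the corresponding combinations of the $\tilde x_n$ and $\tilde f_n$. Consequently:

- their norms are at most $10^3k^\kappa+o(1)$;
- they are weakly null, since $X$ is reflexive and the supports of the approximating combinations tend to infinity;
- $g_j(u_j)\to0$.

The summability of the off-diagonal terms also gives $B(u_j,g_j)\to k\delta$. Normalizing and using (5), we obtain
$$d\ge\frac{k|\delta|}{10^6k^{2\kappa}}=\frac{k^{\theta/2}}{10^6}|\delta|\ge2|\delta|>d.$$
This contradiction proves that $d=0$.

Now consider two pairs of weakly null sequences, $(x_n,f_n)$ and $(x'_n,f'_n)$, with
$$\big(f_n(x_n),B(x_n,f_n)\big)\to(a,b),\qquad\big(f'_n(x'_n),B(x'_n,f'_n)\big)\to(a',b').$$
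Pass to a subsequence of the second pair so that all cross terms, for both the duality pairing and $B$, tend to zero. Applying $d=0$ to $a'x_n-ax'_n$ and $f_n+f'_n$ gives $a'b=ab'$.

If some such limit has $a'\ne0$, put $\lambda=b'/a'$. Otherwise put $\lambda=0$. In either case every limit $(a,b)$ satisfies $b=\lambda a$. Passing to subsequences proves the proposition. $\square$

### Proof of Theorem A

Part 1 is Lemma 8(c). For part 2, let $T:Y\to X/Z$. Apply Proposition 10 with $V=Z^\perp=(X/Z)^*$ and $B(x,f)=f(Tx)$. Put $K=T-\lambda\pi|_Y$.

Suppose $K$ is not compact. By reflexivity there is a weakly null sequence $(x_n)$ in $Y$ with $\inf_n\|Kx_n\|>0$. Choose $f_n$ in the unit ball of $V$ with $f_n(Kx_n)=\|Kx_n\|$. Passing to a subsequence, assume that $f_n\to f$ weakly. Then $f(Kx_n)\to0$, and Proposition 10 gives $(f_n-f)(Kx_n)\to0$. This is a contradiction.

Proposition 10 is symmetric in $X$ and $X^*$, so the same proof applies to $X^*$.

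*Real scalars.* Choose $\Gamma$ in the upper half-circle with $\omega(\Gamma)=\theta/2$, and construct the norms for $z\in\Gamma$ as before. On the conjugate arc $\Gamma'$, put $\|x\|_z=\|\bar x\|_{\bar z}$. Use the $\ell_2$-norm off $\Gamma\cup\Gamma'$. Section 4 then applies with $\Gamma\cup\Gamma'$ in place of $\Gamma$.

The map $F\mapsto F^\sharp$, where $F^\sharp(z)=\overline{F(\bar z)}$, preserves the supremum of the boundary norms, and of the dual boundary norms. So conjugation is an isometry of the resulting complex space. Take its real part. The dual of this real space is isometrically the real part of the complex dual.

For real $x_n,f_n$, take $h$ real in Step 1, and replace each of $F^0,H,G^0$ by its average with its image under $\sharp$. Define $\varphi_N$ using $\Gamma\cup\Gamma'$. All analytic functions in Proposition 9 are then fixed by $\sharp$. Choose labels and codes only on $\Gamma$. Estimates (15) and (16) hold on $\Gamma'$ by symmetry. The rest of the proof is unchanged. $\square$

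### Proof of Corollary B

A subspace of a quotient of $X$ has the form $Y/Z$ with $Z\subset Y\subset X$. Let $T$ be an operator on $Y/Z$. By Theorem A, $(T-\lambda I)\pi|_Y$ is compact for some $\lambda$. Since $\pi|_Y$ is a quotient map onto $Y/Z$, the operator $T-\lambda I$ is compact. The same argument applies to $X^*$.

A projection of the form scalar plus compact has finite rank or finite corank. This gives the QHI property.

A non-scalar operator $\lambda I+K$ commutes with the nonzero compact operator $K$. Lomonosov's theorem [20] states that a non-scalar operator on a complex Banach space commuting with a nonzero compact operator has a nontrivial hyperinvariant subspace. $\square$

### Proof of Theorem C

A space has the *compact approximation property* (CAP) if its identity can be approximated by compact operators, uniformly on compact sets. We use the following theorem of Szankowski ([27]; see [19, Theorem 1.g.6]).

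> If every subspace of a Banach space has the CAP, then the space has type $2-\varepsilon$ and cotype $2+\varepsilon$ for every $\varepsilon\in(0,1)$.

The vector $e_n$ is a $z$-label of $\pm e_n$. By Lemma 7, for each $N$ there is a set $A$ of size $N$ such that, for all choices of signs,
$$\int\Big\|\sum_{n\in A}\pm e_n\Big\|_z^2\,d\mu\le36\sqrt N+1.$$
Lemma 8(a) gives $\|\sum_{n\in A}\pm e_n\|\le7N^\kappa$. Since $\kappa<1/2$, the space $X$ fails cotype $2+\varepsilon$ for small $\varepsilon$. Hence it has a subspace $E$ without the CAP. This subspace is separable, infinite-dimensional and uniformly convex.

By Corollary B, the space $\mathcal K(E)$ of compact operators has codimension one in $\mathcal L(E)$. It remains to show that $\mathcal K(E)$ is reflexive. The argument is of a known kind; compare [17, 10, 13].

Let $(K_n)$ be bounded in $\mathcal K(E)$. Since $E$ is separable and reflexive, a subsequence converges in the weak operator topology. Write its limit as $\lambda I+K$, with $K$ compact.

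If $\lambda\ne0$, the compact operators $(K_n-K)/\lambda$ converge to $I$ in the weak operator topology. Suitable convex combinations converge to $I$ strongly. Being uniformly bounded, they converge uniformly on compact sets. This contradicts the failure of the CAP. Thus $\lambda=0$.

Give the unit balls $B_E$ and $B_{E^*}$ their compact weak topologies. The map
$$S\longmapsto\big((x,f)\mapsto f(Sx)\big)$$
embeds $\mathcal K(E)$ isometrically in $C(B_E\times B_{E^*})$. Under this embedding, our subsequence converges to $K$ boundedly and pointwise. By dominated convergence, it converges weakly. The Eberlein–Šmulian theorem shows that $\mathcal K(E)$, and hence $\mathcal L(E)$, is reflexive. $\square$
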